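\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left<#1\right>}
\newcommand{\gw}{\omega}
\newcommand{\N}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Pluriclosed manifolds with a nondegenerate current]{Pluriclosed manifolds with a nondegenerate closed positive current}
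\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a criterion of Grauert--Riemenschneider type for the existence of K\"ahler metrics. A compact pluriclosed manifold is K\"ahler once it carries a closed positive current of bidimension $(1,1)$ whose absolutely continuous part is nondegenerate on a set of positive measure. The conjectures of Streets--Tian and Fino--Vezzoni follow. The proof maximizes the volume form in an Aeppli class and extracts a K\"ahler current from approximate maximizers.
\end{abstract}


\maketitle

\section{Introduction}

Kodaira's embedding theorem requires a curvature form which is positive everywhere. The solution of the Grauert--Riemenschneider conjecture by Siu \cite{Siu} and Demailly \cite{DemaillyMorse} showed that a semipositive curvature form which is positive at one point already makes a compact complex manifold Moishezon. Transcendental versions were conjectured by Demailly and P\u{a}un \cite{DemaillyPaun} and by Boucksom \cite{Boucksom}, and are known when Monge--Amp\`ere masses are bounded \cite{BGL}. Negative curvature can also force a manifold to be K\"ahler. Lee and Streets \cite{LeeStreets} proved this for manifolds carrying a \emph{pluriclosed} metric, that is, one with $\del\delb\gw = 0$, together with a second metric of negative curvature operator. They used the pluriclosed flow to produce a K\"ahler current. The curvature question has since been absorbed by the proofs of Kobayashi's ampleness conjecture \cite{OpenAI, LSWZ, QinTian}.

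This leaves the question of what makes a pluriclosed manifold K\"ahler when nothing is assumed about curvature. There are two standard conjectures. Streets and Tian \cite{PCF} asked whether every compact \emph{Hermitian-symplectic} manifold is K\"ahler; here one is given a closed real $2$-form with positive definite $(1,1)$ part. Fino and Vezzoni \cite{FinoVezzoni} conjectured that a compact pluriclosed manifold is K\"ahler if it also has a \emph{balanced} metric, one with $d\gw^{n-1} = 0$. These statements are known for surfaces \cite{Buchdahl, Lamari, LiZhang, PCF}, manifolds of Fujiki class $\mathcal C$ \cite{Chiose}, twistor spaces \cite{Verbitsky}, and homogeneous quotients \cite{EFV, CaoChen, Kwong}. For a further recent case of the second see \cite{ChenZheng}.

Both conjectures assume strict positivity at every point, as Kodaira's theorem does. Our main result shows that positivity on a set of positive measure is enough. A positive current $\Theta$ of bidimension $(1,1)$ is a measure with values in the semipositive Hermitian forms on the cotangent bundle, and we write $\Theta_{ac}$ for its absolutely continuous part. The \emph{Aeppli class} of a pluriclosed metric $h$ consists of the forms $\gw_h + d^{1,1}\alpha$, where $\alpha$ is a real $1$-form and $d^{1,1}\alpha$ is the $(1,1)$ part of $d\alpha$.

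\begin{thm} \label{t:main} Let $(M^{2n}, J, h)$ be a compact connected Hermitian manifold with $h$ pluriclosed. Then the following are equivalent:
\begin{enumerate}
\item There is a closed positive current $\Theta$ of bidimension $(1,1)$ with $\det \Theta_{ac} > 0$ on a set of positive measure.
\item There is $t > 0$ such that no Hermitian metric $\gw$ in the Aeppli class of $h$ satisfies $\gw^n \geq t \gw_h^n$ on all of $M$.
\item $(M^{2n}, J)$ is K\"ahler, and the Aeppli class of $h$ contains a K\"ahler metric.
\end{enumerate}
\end{thm}

\noindent For example, (1) holds if there is a closed semipositive $(n-1,n-1)$-form which is positive definite at a single point. Condition (1) is the analogue in bidimension $(1,1)$ of the hypothesis of Boucksom's conjecture. The theorem has the following consequences.

\begin{cor} \label{c:kahler} A compact connected complex manifold $(M^{2n}, J)$ is K\"ahler in each of the following cases:
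\begin{enumerate}
\item It is Hermitian-symplectic.
\item It admits a pluriclosed metric and a balanced metric.
\item It admits a pluriclosed metric and a closed positive $(1,1)$ current $S$ with $\int S_{ac}^n > 0$, whose non-pluripolar product $\IP{S^{n-1}}$ has finite mass.
\end{enumerate}
\end{cor}

\begin{cor} \label{c:distribution} On a compact connected pluriclosed manifold which is not K\"ahler, there is a measurable field of proper subspaces of $T^{1,0}M$ to which the absolutely continuous part of every closed positive current of bidimension $(1,1)$ is tangent almost everywhere.
\end{cor}

\noindent We do not know whether the finite mass assumption in Corollary \ref{c:kahler} (3) can be removed, and we do not settle the conjectures of Demailly--P\u{a}un and Boucksom.

The substance of Theorem \ref{t:main} is that (2) implies (3). We maximize the constant $t$ in an inequality of the form $\det g \geq t e^{\rho} (1 + c \tr_h g) \det h$ over the Aeppli class, with upper bounds imposed on the size and the mass of $g$. This is a convex problem, and its Lagrange multiplier is close to a closed form of bidimension $(1,1)$. We combine two integral identities, with weights chosen so that their worst terms cancel, to show that the torsion of the maximizer is small away from the region where the size constraint is active. The estimate is used twice. It first shows that all metrics in the class have uniformly bounded volume. With this in hand, the factor $1 + c \tr_h g$ shows that suitably truncated maximizers converge to closed positive currents. Varying $\rho$ gives a K\"ahler current, and we finish as in \cite{LeeStreets} with the theorems of Demailly--P\u{a}un and Chiose.

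Several ingredients have a history. Volume functionals on Aeppli classes were studied by Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST} and by Dinew and Popovici \cite{DinewPopovici}. The latter reduced the Streets--Tian question for threefolds to the existence of a smooth critical point. One of our identities is the formula behind the fact that a pluriclosed, conformally balanced metric is K\"ahler \cite{AlexandrovIvanov, IvanovPapadopoulos}. The other is an integrated version of the second order estimate of Aubin and Yau \cite{Yau}. The last step combines duality in the manner of Lamari \cite{Lamari} with a Cauchy--Schwarz argument of Chiose \cite{ChioseRank} and Popovici \cite{Popovici}. We never show that a smooth maximizer exists; one weak derivative of the approximate maximizers is all that is used.

\section{Proofs of Theorems}

\subsection{Reduction to a convex problem}

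We assume $n \geq 2$ and identify a Hermitian form $g$ with its $(1,1)$-form $\gw_g$. Integrals of functions are taken against the probability measure $\mu$ proportional to $\gw_h^n$. Unmarked norms use $h$, and $\N$ is the Chern connection of $h$. Put
\begin{align*}
u = \tr_h g, \qquad v = \tr_g h, \qquad \sigma = \frac{\det g}{\det h},
\end{align*}
and let $\sigma_2$ be the second elementary symmetric function of the eigenvalues $\lambda_i$ of $g$. Pointwise computations are made in coordinates in which $h$ is the identity and $g$ is diagonal at the given point.

Let $\cA = \{h + d^{1,1}\alpha : \alpha \in W^{1,2}\}$, and let $\cP$ be the set of smooth Hermitian metrics in the Aeppli class. For $\rho \in C^{\infty}(M)$ define
\begin{align*}
\ell(\rho) = \sup_{g \in \cP} \inf_M \left( \log \sigma(g) - \rho \right).
\end{align*}
Condition (2) of Theorem \ref{t:main} says that $\ell(0) < \infty$, and hence that $\ell(\rho) < \infty$ for all $\rho$. \emph{We assume this through \S \ref{ss:estimates}.}

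\begin{lemma} \label{l:approx} The set $\cA$ is closed in $L^2$. If $g \in \cA$ is bounded and uniformly positive, then $g$ is the almost everywhere limit of a uniformly bounded sequence in $\cP$, and $\operatorname{ess\,inf} (\log \sigma(g) - \rho) \leq \ell(\rho)$.
\begin{proof} We may take $d^*\alpha = 0$. The operator $(d^{1,1}, d^*)$ has injective symbol, which gives the first claim. It also shows that $\alpha$ lies in every $W^{1,r}$, $r < \infty$, when $g$ is bounded, so that $\alpha$ is continuous. Mollify $\alpha$ in holomorphic charts and patch with a partition of unity. The resulting smooth elements of $\cA$ differ from the patched mollifications of $g$ by terms tending to zero uniformly. The remaining claims follow from this and the concavity of $\log \det$.
\end{proof}
\end{lemma}

Fix $\rho$, and write $\ell = \ell(\rho)$ and $B = \sup \rho + n + 2$. For each large integer $j$ choose $\hat g \in \cP$ with $\log \sigma(\hat g) - \rho \geq \ell - 1/j$. Given $L$, set
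\begin{align*}
R = jL, \qquad \Lambda = e^R, \qquad c = R^{-\frac{n-1}{n}}, \qquad W = 1 + cu, \qquad q = c/W,
\end{align*}
and for $g > 0$ define
\begin{align*}
U_0(g) = - \log \sigma + \log W + P(\brs{g}^2), \qquad P(t) = (t - \Lambda^2)_+^3, \qquad U = U_0 + \rho.
\end{align*}
Choose $L = L_j \geq j$ so large that $\tr_h \hat g \leq L/2$, $U_0(\hat g) \leq \Lambda$ and $U(\hat g) \leq - \ell + 2/j$. Note that $-\ell + 2/j \leq B$.

Let $a^{i \bar l} = - \del U_0 / \del g_{i \bar l}$. Its eigenvalues are $a_i = a_i^0 - 2 P' \lambda_i$, where $a_i^0 = \lambda_i^{-1} - q$ satisfies
\begin{align} \label{f:abounds}
\frac{1}{\lambda_i} \geq a_i^0 \geq \frac{1}{\lambda_i W}, \qquad a_i^0 \geq \frac{c \lambda_l}{\lambda_i W} \quad (l \neq i).
\end{align}
For a complex matrix $X$, the Cauchy--Schwarz inequality and $qu \leq 1$ give $q^2 \brs{\tr X}^2 \leq q \sum_l \brs{X_{l \bar l}}^2 / \lambda_l$. Therefore
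\begin{align} \label{f:hessian}
U_0''(X, \bar X) \geq \sum_{i,l} \frac{a_i^0}{\lambda_l} \brs{X_{i \bar l}}^2 + 2 P' \brs{X}^2.
\end{align}
Thus $\cK = \{U_0 \leq \Lambda\}$ is a compact convex set with $C^2$, positively curved boundary, containing $h$ in its interior.

We now change $U_0$ outside $\cK$ to a unitarily invariant $C^2$ function on all Hermitian forms, with Hessian pinched between positive constants. To do so, cut $U_0$ off outside a neighborhood of $\cK$ and add a large multiple of $\beta(r^2)$. Here $r$ is the gauge function of $\cK$ centered at $h$, and $\beta$ is smooth, convex, zero on $(-\infty, 1]$, strictly increasing on $[1, \infty)$ and eventually linear. From now on $U_0$, $U$ and $a$ refer to this extension. For large $j$ we have
\begin{align} \label{f:sublevel}
g \in \cK, \qquad \brs{g} \leq 2 \Lambda, \qquad \sigma \geq W / C \qquad \text{wherever } U \leq B + 2.
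\end{align}

For a large integer $N$ let $E_N(t) = \int_{-\infty}^t e^{N \min(r, B+2)} dr$. The integrand $E_N \circ U$ is uniformly convex in $g$ with Lipschitz gradient. So $\int E_N(U(g))$ has a minimizer $g$ on the set $\{g \in \cA : \int u \leq L\}$. Define $m$ and $w$ by
\begin{align*}
w = e^{N (\min(U, B+2) - m)}, \qquad \int w = 1.
\end{align*}
Since $\int \tr_h h = n < L$, there is a Lagrange multiplier $\kappa \geq 0$ with $\kappa (L - \int u) = 0$ and
\begin{align} \label{f:EL}
\int (w a - \kappa h^{-1}) \cdot d^{1,1} \alpha = 0 \qquad \text{for all } \alpha \in W^{1,2}.
\end{align}

Throughout, $C$ is independent of $j$ and $N$, while $C_j$ may depend on $j$. Until Proposition \ref{p:limit}, $o(1)$ denotes a quantity tending to zero as $N \to \infty$ with $j$ fixed, and we pass freely to subsequences in $N$.

\begin{lemma} \label{l:basic} The minimizers satisfy the following.
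\begin{enumerate}
\item $g \in W^{1,2}$, and $\del_i \big( (w a^{i \bar l} - \kappa h^{i \bar l}) \det h \big) = 0$.
\item As $N \to \infty$, $g$ converges weakly in $L^2$ to a bounded, uniformly positive $g_{\infty} \in \cA$. Moreover $\int_{\{U \geq B+1\}} (1 + \brs{g}^2) = o(1)$ and $- \ell - o(1) \leq m \leq - \ell + 2/j$.
\item If $g' \in \cP$, then $\int w U(g') \geq m + \kappa (L - \int \tr_h g')$. In particular $\kappa L \leq 4/j + o(1)$.
\item $\int_{\{g \in \cK\}} w (v + P' \brs{g}^2) \leq 2n$ and $\int w \brs{g}^2 \leq C_j$.
\end{enumerate}
\begin{proof} Write $g = h + d^{1,1}\alpha$. In a holomorphic chart, test (\ref{f:EL}) with $D_{-t}(\beta^2 D_t \alpha)$, where $D_t$ is a difference quotient and $\beta$ is a cutoff. The map $g \mapsto -wa$ is Lipschitz and strongly monotone, and $d^{1,1}$ has constant coefficients. Hence $\int \beta^2 \brs{D_t g}^2$ is bounded independently of $t$, and (1) follows.

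We have $N E_N(t) \geq e^{N \min(t, B+2)} (1 + N(t - B - 2)_+)$. Comparison with $\hat g$ therefore gives $m \leq - \ell + 2/j \leq B$ and $\int (U - B - 2)_+ \leq e^{-2N}$. Also $\mu\{U \geq m + t\} \leq e^{-Nt}$ for $0 < t \leq 2$. So $\int (U - m)_+ = o(1)$, and since $U$ grows quadratically we obtain the integral bound in (2). As $m \geq \min U$, we may assume that $m \to m_{\infty}$ and $g \rightharpoonup g_{\infty}$. By convexity $U(g_{\infty}) \leq m_{\infty}$ almost everywhere. Thus $g_{\infty}$ takes values in $\cK$ and $\log \sigma(g_{\infty}) - \rho \geq - m_{\infty}$. Lemma \ref{l:approx} gives $m_{\infty} \geq - \ell$.

For (3), integrate $U(g') \geq U(g) - a \cdot (g' - g)$ against $w$ and use (\ref{f:EL}). Note that $\int w U(g) \geq m$, because $\int w \log w \geq 0$. The bound on $\kappa$ is the case $g' = \hat g$.

Finally, (\ref{f:EL}) gives $\int w a \cdot (h - g) = \kappa (n - L) \leq 0$. On $\cK$ we have
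\begin{align*}
a \cdot (h - g) = v - n + q(u - n) + 2 P' (\brs{g}^2 - u) \geq v - 2n + P' \brs{g}^2.
\end{align*}
Outside $\cK$ we have $a \cdot (h - g) \geq U_0(g) - U_0(h) \geq (1 + \brs{g}^2)/C_j$. This proves (4).
\end{proof}
\end{lemma}

\subsection{Integral identities}

Let $\Gamma^r_{ik} = h^{r \bar l} \del_i h_{k \bar l}$ and $H^r_{ki} = \Gamma^r_{ki} - \Gamma^r_{ik}$. Define
\begin{gather*}
Y_{i \bar l k} = \N_k g_{i \bar l} + H^r_{ki} g_{r \bar l}, \qquad \xi_i = h^{k \bar l} Y_{i \bar l k}, \qquad \eta = \xi - \tfrac{1}{2} \del u.
\end{gather*}
Where $g > 0$, its torsion and Lee form are
\begin{align*}
T_{i k \bar l} = \del_i g_{k \bar l} - \del_k g_{i \bar l}, \qquad \theta_k = g^{i \bar l} T_{i k \bar l},
\end{align*}
and $\vartheta$ denotes the Lee form of $h$. One has
\begin{align} \label{f:lee}
\del_i (g^{i \bar l} \det g) = - g^{k \bar l} \theta_k \det g, \qquad \brs{\theta}_g^2 \leq \tfrac{n-1}{2} \brs{T}_g^2,
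\end{align}
where $\brs{T}_g^2$ is summed over all ordered triples of indices.

Call a function on $M$ \emph{admissible} if it is a Lipschitz function of $(x, g(x))$ which vanishes unless $g$ lies in a compact set of positive forms. Admissible functions belong to $W^{1,2}$. The identity $\del \delb \gw_g = 0$ holds in $W^{-1,2}$, so it can be paired with $W^{1,2}$ tensors.

\begin{lemma} \label{l:bochner} If $\varphi$ is admissible, then
\begin{align*}
\int \sigma \left[ \varphi \left( \tfrac{1}{2} \brs{T}_g^2 - \brs{\theta}_g^2 \right) + \Re \IP{\theta, \del \varphi}_g \right] = 0.
\end{align*}
\begin{proof} The pluriclosed condition says that $\del_{\bar r} T_{i k \bar l}$ is symmetric in $l$ and $r$. Pair it with $\varphi \det g \, (g^{i \bar l} g^{k \bar r} - g^{i \bar r} g^{k \bar l})$ and use the antisymmetry of $T$. This shows that $T_{i k \bar l} \, \del_{\bar r} (\varphi \det g \, g^{i \bar l} g^{k \bar r})$ has integral zero. Now apply (\ref{f:lee}) and $g^{k \bar r} T_{i k \bar l} \del_{\bar r} g^{i \bar l} = \tfrac{1}{2} \brs{T}_g^2$.
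\end{proof}
\end{lemma}

\begin{lemma} \label{l:AY} Let
\begin{align*}
\cQ = \sum_k U_0''(\N_k g, \N_{\bar k} g) + 2 \Re \sum a^{i \bar l} \overline{H^r_{kl}} \N_k g_{i \bar r}.
\end{align*}
If $\chi \geq 0$ is admissible, or if $\chi = 1$, then
\begin{gather} \label{f:AY}
\begin{split}
\int w \left[ \chi \cQ + 2 \Re \big( a^{i \bar l} \eta_i \del_{\bar l} \chi \big) \right] &+ \int \Re \IP{\del (\chi w), \del U}\\
\leq&\ 2 \kappa \Re \int \chi \IP{\eta, \vartheta} + C \int \chi w \left( 1 + \brs{\N U} + \brs{a} \brs{g} \right).
\end{split}
\end{gather}
Furthermore, wherever $g \in \cK$,
\begin{align} \label{f:Qbound}
\cQ \geq \frac{1}{u} \sum_i a_i^0 \brs{\xi_i}^2 - C \left( uv + P' \brs{g}^2 \right).
\end{align}
\begin{proof} Write $\equiv$ for equality modulo terms linear in $g$ with smooth coefficients. At a point where $h$ is the identity, summing over $k$ and $r$,
\begin{align*}
\del_{\bar l} \xi_i \equiv&\ \del_k \del_{\bar l} g_{i \bar k} - \overline{\Gamma^r_{lk}} \del_k g_{i \bar r} - \Gamma^r_{ik} \del_{\bar l} g_{r \bar k},\\
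\del_i \del_{\bar l} u \equiv&\ \del_i \del_{\bar l} g_{k \bar k} - \overline{\Gamma^r_{lk}} \del_i g_{k \bar r} - \Gamma^r_{ik} \del_{\bar l} g_{r \bar k}.
\end{align*}
The pluriclosed condition gives $\del_k \del_{\bar l} g_{i \bar k} + \del_i \del_{\bar k} g_{k \bar l} - \del_i \del_{\bar l} g_{k \bar k} = \del_k \del_{\bar k} g_{i \bar l}$. We obtain the tensor identity
\begin{align*}
\del_{\bar l} \eta_i + \del_i \bar\eta_{\bar l} \equiv \N_{\bar k} \N_k g_{i \bar l} + \overline{H^r_{kl}} \N_k g_{i \bar r} + H^r_{ki} \N_{\bar k} g_{r \bar l}.
\end{align*}
Pair it with $\chi w a^{i \bar l}$ and integrate by parts. By Lemma \ref{l:basic} (1) and (\ref{f:lee}) for $h$, the left side yields
\begin{align*}
- 2 \Re \int w a^{i \bar l} \eta_i \del_{\bar l} \chi + 2 \kappa \Re \int \chi \IP{\eta, \vartheta}.
\end{align*}
On the right use $a \cdot \N g = - \N (U - \rho)$ and $\N a = - U_0'' \N g$. This gives
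\begin{align*}
\int \chi w \cQ + \int \Re \IP{\del(\chi w), \del (U - \rho)}
\end{align*}
up to errors of the stated size. One more integration by parts bounds the term containing $\rho$ by $C \int \chi w$, and (\ref{f:AY}) follows.

For (\ref{f:Qbound}), apply (\ref{f:hessian}) and complete the squares to get
\begin{align*}
\cQ \geq \sum_{i,l,k} \frac{a_i^0}{\lambda_l} \brs{Y_{i \bar l k}}^2 - C \left( uv + P' \brs{g}^2 \right).
\end{align*}
Then use $\brs{\xi_i}^2 \leq u \sum_k \brs{Y_{i \bar k k}}^2 / \lambda_k$.
\end{proof}
\end{lemma}

\subsection{A priori estimates} \label{ss:estimates}

Put $p = qu \in [0,1)$ wherever $g > 0$.

\begin{lemma} \label{l:crude} One has
\begin{align} \label{f:crude}
\int w \brs{\N g}^2 + N \int_{\{U < B+2\}} w \brs{\N U}^2 \leq C_j.
\end{align}
For each $t > 0$ the set $\{\brs{U - m} > t\}$ has $w\mu$-measure $o(1)$. The set $\{g \in \cK,\ P > 1\}$ has $w\mu$-measure at most $C \Lambda^{-2}$. Finally,
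\begin{align} \label{f:pbound}
u \leq C W v^{n-1} \ \text{ on } \{\brs{U - m} \leq 1,\ P \leq 1\}, \qquad c \int_{\{U \leq B+2\}} w p \leq \frac{C}{R} + o(1).
\end{align}
\begin{proof} Take $\chi = 1$ in (\ref{f:AY}). We have $\cQ \geq \brs{\N g}^2 / C_j - C_j (1 + \brs{g}^2)$ and $\brs{a} \leq C_j (1 + \brs{g})$. Also $\N w = N w \N U$ on $\{U < B + 2\}$, and $\N w = 0$ elsewhere. Since $\eta$ is a first order linear expression in $g$, the term containing $\kappa$ is at most $C \kappa \int \brs{g}$. So (\ref{f:crude}) follows from Lemma \ref{l:basic}.

By (\ref{f:crude}), $\int \brs{\N w^{1/2}}^2 \leq C_j N$, so the norm of $w$ in $L^{n/(n-1)}$ is at most $C_j N$. For $0 < t \leq 2$ we have $w \geq e^{Nt}$ on $\{U > m + t\}$ and $w \leq e^{-Nt}$ on $\{U < m - t\}$. Hence both sets have $w\mu$-measure $o(1)$. The bound for $\{P > 1\}$ follows from Lemma \ref{l:basic} (4), since $P' \brs{g}^2 \geq \Lambda^2$ there.

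On the set in (\ref{f:pbound}), $\sigma = W e^{\rho + P - U} \leq CW$. Also $\sigma \geq u v^{1-n}/n$, and the first inequality follows. It gives $p \leq C c v^{n-1}$, and so $p \leq p^{1/(n-1)} \leq C c^{1/(n-1)} v$. Now integrate, using Lemma \ref{l:basic} (4) and $c^{n/(n-1)} = 1/R$.
\end{proof}
\end{lemma}

Fix a smooth cutoff $\gamma = \gamma(U) \in [0,1]$, equal to $1$ for $U \leq B+1$ and to $0$ for $U \geq B + 2$. Where $U < B+2$, put
\begin{align*}
s = \log (1 + u), \qquad \psi = \log (w / \sigma).
\end{align*}
If $s < R$, then $P = 0$ and $a = a^0$ is positive definite. There we write $\IP{\cdot, \cdot}_a$ for the real inner product which $a$ defines on $(1,0)$-forms. Let
\begin{align*}
b = \frac{1}{2n}, \qquad \Phi(\psi) = \left( 1 + e^{-b \psi / 2} \right)^{-2/b}, \qquad z = \frac{\Phi'}{\Phi} \in (0,1).
\end{align*}
Then
\begin{align} \label{f:Phi}
\Phi \leq \min(1, e^{\psi}), \qquad \Phi'' = \left( z - \tfrac{b}{2} (1 - z) \right) \Phi'.
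\end{align}

\begin{prop} \label{p:estimate} One has
\begin{align*}
\int_{\{s \leq R/2\}} \gamma w \left[ \Phi \left( e^{-s} + R^{-1} \right) \brs{\del s}_a^2 + R \, \Phi' \left( \brs{\del \psi}_a^2 + \brs{T}_g^2 \right) \right] \leq C + o(1).
\end{align*}
\begin{proof} On the support of $\gamma$, the form $g$ lies in a compact set of positive forms independent of $N$. By (\ref{f:crude}), any term bounded there by $C_j w (1 + \brs{\N g}) \brs{\N U}$ has integral $o(1)$. This will account for the derivatives of $\gamma$.

\emph{Step 1: the Euler--Lagrange equation.} On $\{s < R,\ U < B+2\}$ we have $w \det h = e^{\psi} \det g$ and $wq = c e^{\psi + \rho - U}$. By (\ref{f:lee}), Lemma \ref{l:basic} (1) becomes
\begin{align} \label{f:theta}
\frac{\theta_i}{\lambda_i} = a_i \del_i \psi + e_i, \qquad e = q (\del U - \del \rho + \vartheta) + \frac{\kappa}{w} \vartheta.
\end{align}
Since $a_i \geq 1/(uW)$, we have
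\begin{align*}
\sum_i \frac{\brs{e_i}^2}{a_i} \leq C \cE^2, \qquad \text{where } \cE^2 := c p \, (1 + \brs{\N U}^2) + \frac{\kappa^2 u W}{w^2}.
\end{align*}
By (\ref{f:Phi}) and (\ref{f:sublevel}), $\Phi W / w \leq W / \sigma \leq C$. Also $\int \gamma u \leq L + o(1)$ and $\kappa^2 L \leq C/R + o(1)$, by Lemma \ref{l:basic}. Together with Lemma \ref{l:crude} this gives
\begin{align} \label{f:error}
\int_{\{s < R\}} \gamma w \Phi \cE^2 \leq \frac{C}{R} + o(1).
\end{align}

\emph{Step 2: the weights.} Let $k = 16n$ and $d = (R - s)_+$, and set
\begin{align*}
F_0 = \min \left( 1, \tfrac{d}{2k} \right)^k, \qquad \Psi = 8 - e^{-s} + \frac{s}{R}, \qquad F = F_0 \Psi, \qquad G(s) = \int_s^{\infty} F.
\end{align*}
On $[0,R]$ we have $7 \leq \Psi \leq 9$, $R^{-1} \leq \Psi' \leq 2$ and $G \leq 9R$. We claim that
\begin{align} \label{f:weights}
F - F' \geq \tfrac{2}{3} F \geq F_0 \Psi', \qquad F^2 \leq \left( 1 + \tfrac{b}{8} \right) (F - F') G.
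\end{align}
The first assertion holds because $F_0$ is nonincreasing in $s$. For the second, note that $G \geq \Psi(s) \int_s^R F_0$, since $\Psi$ is increasing. If $d < 2k$, then $F - F' \geq kF/d$ and $G \geq Fd/(k+1)$, which suffices as $1/k = b/8$. If $d \geq 2k$, then $G \geq \tfrac{3}{2} F$, which also suffices.

For $s < R$ define
\begin{align*}
f(s, \psi) = A e^{s - R} + \Phi(\psi) F(s), \qquad A = 5 e^{2k}.
\end{align*}
This function is bounded by $C$. The choice of $A$ ensures $f_s \geq \Phi F_0 \Psi'$, and we have $f - f_s = \Phi (F - F')$ and $f_{\psi} = \Phi' F$.

\emph{Step 3: the first inequality.} Apply (\ref{f:AY}) with $\chi = \gamma (A e^{-R} + e^{-s} \Phi F)$. This equals $\gamma e^{-s} f$ for $s < R$ and $\gamma A e^{-R}$ for $s \geq R$. By (\ref{f:sublevel}), $\chi \leq C \gamma / (1 + u)$. Hence Lemma \ref{l:basic} (4) bounds the last term of (\ref{f:AY}), and the contribution of the error in (\ref{f:Qbound}), by $C + o(1)$.

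Next, $\del w = N w \del U$ and $\del \psi = N \del U - \del \log \sigma$, while $\chi$ is nondecreasing in $\psi$. So the terms of $\int \Re \IP{\del (\chi w), \del U}$ containing $N$ are nonnegative, and the others are $o(1)$.

Consider the term containing $\kappa$. On $\{U \geq B + 1\}$ we have $w \geq e^N$, so by (\ref{f:crude}) and Lemma \ref{l:basic} the integral of $\brs{\eta}$ over this set is $o(1)$. We may therefore replace $\gamma A e^{-R}$ by $A e^{-R}$ and integrate by parts. This part of the term is then at most $C \kappa e^{-R} \int \brs{g} + o(1) \leq C + o(1)$. Put
\begin{align*}
\hat\xi = e^{-s} \xi, \qquad \tau = \hat\xi - \del s,
\end{align*}
so that $2 e^{-s} \eta = \hat\xi + \tau$. The remaining part is at most $C \int \gamma w \Phi F_0 \cE (|\hat\xi|_a + \brs{\tau}_a)$, again because $a_i \geq 1/(uW)$.

Finally, use (\ref{f:Qbound}) and $\langle \del s, \hat\xi + \tau \rangle_a = |\hat\xi|_a^2 - \brs{\tau}_a^2$. In the region $s \geq R$ the main term of (\ref{f:Qbound}) is nonnegative and can be dropped. With all integrals from now on over $\{s < R\}$, we arrive at
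\begin{gather} \label{f:first}
\begin{split}
\int \gamma w \Big[ f_s |\hat\xi|_a^2 + \Phi (F - F') \brs{\tau}_a^2 &+ \Phi' F \langle \del \psi, \hat\xi + \tau \rangle_a \Big]\\
\leq&\ C + C \int \gamma w \Phi F_0 \cE \big( |\hat\xi|_a + \brs{\tau}_a \big) + o(1).
\end{split}
\end{gather}

\emph{Step 4: the second inequality.} Apply Lemma \ref{l:bochner} with $\varphi = \gamma e^{\psi} \Phi'(\psi) G(s)$. By (\ref{f:theta}) and $\lambda_i \leq 1/a_i$, for any $(1,0)$-form $\beta$,
\begin{align*}
\Re \IP{\theta, \beta}_g = \IP{\del \psi, \beta}_a + O(\cE \brs{\beta}_a), \qquad \brs{\theta}_g \leq \brs{\del \psi}_a + C \cE.
\end{align*}
By (\ref{f:lee}), $\tfrac{1}{2} \brs{T}_g^2 - \brs{\theta}_g^2 \geq \tfrac{1}{4} \brs{T}_g^2 - (1 - b) \brs{\theta}_g^2$. Since $G' = -F$ and $\brs{\Phi''} \leq \Phi'$, we obtain
\begin{gather} \label{f:second}
\begin{split}
\int \gamma w \Big[ \tfrac{1}{4} \Phi' G \brs{T}_g^2 &+ (b \Phi' + \Phi'') G \brs{\del \psi}_a^2 - \Phi' F \IP{\del \psi, \del s}_a \Big]\\
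\leq&\ C \int \gamma w \Phi' \cE \left( G \brs{\del \psi}_a + G \cE + F \brs{\del s}_a \right) + o(1).
\end{split}
\end{gather}

\emph{Step 5: cancellation.} Add (\ref{f:first}) and (\ref{f:second}). The cross terms combine to $2 \Phi' F \IP{\del \psi, \tau}_a$. By (\ref{f:Phi}),
\begin{align*}
b \Phi' + \Phi'' \geq \left( (1 + \tfrac{b}{4}) z + \tfrac{b}{4} \right) \Phi',
\end{align*}
and by (\ref{f:weights}),
\begin{align*}
2 \Phi' F \brs{\del \psi}_a \brs{\tau}_a \leq (1 + \tfrac{b}{4}) z \, \Phi' G \brs{\del \psi}_a^2 + \frac{1 + b/8}{1 + b/4} \, \Phi (F - F') \brs{\tau}_a^2.
\end{align*}
So the sum of the left sides is at least $C^{-1} I$, where
\begin{align*}
I = \int \gamma w \left[ \Phi F_0 \Psi' \big( |\hat\xi|_a^2 + \brs{\tau}_a^2 \big) + \Phi' G \big( \brs{\del \psi}_a^2 + \brs{T}_g^2 \big) \right].
\end{align*}
As $\Psi' \geq 1/R$, $G \leq 9R$ and $\Phi' \leq \Phi$, the sum of the right sides is at most
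\begin{align*}
C + \tfrac{1}{2} C^{-1} I + C' R \int \gamma w \Phi \cE^2 + o(1).
\end{align*}
By (\ref{f:error}), $I \leq C + o(1)$. To conclude, note that $\del s = \hat\xi - \tau$, and that $F_0 = 1$ and $G \geq R$ when $s \leq R/2$.
\end{proof}
\end{prop}

Now define the admissible function
\begin{align*}
y = \gamma \, (1 - 2s/R)_+ \Upsilon(\psi), \qquad \Upsilon^2 = e^{\psi} \Phi'(\psi).
\end{align*}
By (\ref{f:Phi}), $\Upsilon$ is an increasing bijection from $\mathbb R$ to $(0, \infty)$ with $\Upsilon' \leq \Upsilon$. Also $\sigma y^2 \leq w$. Proposition \ref{p:estimate} gives
\begin{align} \label{f:ybound}
\int \sigma \left( \brs{\del y}_a^2 + y^2 \brs{T}_g^2 \right) \leq \frac{C}{R} + o(1).
\end{align}

We record one more fact about the limit $N \to \infty$. Let $y_1 = \min(y,1)$. By (\ref{f:ybound}) and (\ref{f:crude}), both $y_1$ and $y_1 g$ are bounded in $W^{1,2} \cap L^{\infty}$ independently of $N$. So they converge strongly in $L^2$ along a subsequence, to some $y_{\infty} \in [0,1]$ and to $y_{\infty} g_{\infty}$ respectively. Together with Lemma \ref{l:basic} (2), this gives
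\begin{align} \label{f:masses}
\int y_1^2 \sigma_2(g) \leq \int \sigma_2(g_{\infty}) + o(1), \qquad \int_{\{U < B+2\}} u \leq \int \tr_h g_{\infty} + o(1).
\end{align}

For each $j$ we now fix $N$ so large that all the terms $o(1)$ above are at most $1/R$, taking $t = 1/j$ in Lemma \ref{l:crude}. This leaves a single sequence $(g, w, y)$ indexed by $j$, along which $m \to - \ell$.

\begin{prop} \label{p:limit} After passing to a subsequence, as $j \to \infty$ the functions $y$ converge in $L^1$ to a positive constant $y_0$, and $w \to e^{\rho} / \int e^{\rho}$ in $L^1$.
\begin{proof} By (\ref{f:abounds}), (\ref{f:sublevel}) and (\ref{f:ybound}),
\begin{align*}
\left( \int \brs{\N y} \right)^2 \leq C \int \sigma \brs{\del y}_a^2 \int_{\{U < B+2\}} \frac{uW}{\sigma} \leq \frac{CL}{R} = \frac{C}{j}.
\end{align*}
Also $\int y^2 \leq C$. By the Poincar\'e inequality we may assume that $y \to y_0 \geq 0$ in $L^1$.

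For $K > 0$ let $\cG_K = \{\brs{U - m} \leq 1/j,\ P \leq 1,\ v \leq K\}$. Lemmas \ref{l:basic} and \ref{l:crude} give
\begin{align} \label{f:tail}
\limsup_{j \to \infty} \int_{M \setminus \cG_K} w \leq \frac{2n}{K}.
\end{align}
By (\ref{f:pbound}) and $c \to 0$, for large $j$ we have $u \leq K' := C K^{n-1}$ on $\cG_K$. Hence on $\cG_K$ we have $P = 0$ and $\gamma = 1$, while $s/R \to 0$ and $\sigma \to e^{\rho + \ell}$ uniformly.

Let $\beta(u)$ be a cutoff equal to $1$ for $u \leq K'$ and to $0$ for $u \geq K' + 1$. On the support of $\beta y$, both $\sigma$ and $a$ are bounded below in terms of $K$. So (\ref{f:ybound}) and the term containing $e^{-s}$ in Proposition \ref{p:estimate} bound $\beta y$ in $W^{1,2}$, and hence in $L^{2n/(n-1)}$, uniformly in $j$. For $\psi \geq 0$ one has $e^{(1 - b/2)\psi} \leq C \Upsilon^2$. Therefore $w = \sigma e^{\psi}$ is bounded in $L^r(\cG_K)$, where
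\begin{align*}
r = \left( 1 - \frac{b}{2} \right) \frac{n}{n-1} > 1.
\end{align*}
With (\ref{f:tail}), this shows that the sequence $w$ is uniformly integrable.

Take $K = 8n$. Uniform integrability and (\ref{f:tail}) show that $w \geq 1/4$ on a subset of $\cG_K$ whose measure is bounded below. On this subset $y$ is bounded below, so $y_0 > 0$.

It follows that $w \geq \sigma y^2 \geq y_0^2 / C$ outside a set of measure tending to zero. By (\ref{f:tail}) again, $\limsup \mu(M \setminus \cG_K) \leq C/(y_0^2 K)$ for every $K$. Thus $\sigma \to e^{\rho + \ell}$ and $\Upsilon(\psi) \to y_0$ in measure, and $w = \sigma e^{\psi}$ tends in measure to a constant multiple of $e^{\rho}$. Uniform integrability and $\int w = 1$ complete the proof.
\end{proof}
\end{prop}

\subsection{Proofs}

We use three known results. The first two are due to Demailly and P\u{a}un (\cite{DemaillyPaun} Theorem 0.6 and Corollary 0.3), and the third to Chiose \cite{Chiose}.
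\begin{enumerate}
\item[(a)] A compact complex manifold carrying a K\"ahler current, that is, a closed $(1,1)$ current dominating a Hermitian metric, is of Fujiki class $\mathcal C$.
\item[(b)] On a compact K\"ahler manifold, a real $(1,1)$ class $\alpha$ is nef if $\int_V \alpha \wedge \gw^{\dim V - 1} \geq 0$ for all irreducible analytic subsets $V$ of positive dimension and all K\"ahler forms $\gw$.
\item[(c)] A compact manifold of class $\mathcal C$ which admits a pluriclosed metric is K\"ahler.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{t:main}] Clearly (3) implies (1). Assume (1). The pairing of $\Theta$ with $g \in \cP$ is independent of $g$, and it is at least $n \int (\sigma(g) \det \Theta_{ac})^{1/n}$. This bounds $\inf \sigma(g)$ and proves (2).

Now assume (2). We first bound the volume on $\cP$. Fix $g' \in \cP$ and let $j \to \infty$ in Lemma \ref{l:basic} (3). For large $j$ we have $\int \tr_h g' \leq L$, and $U(g') \to \rho - \log \sigma(g')$ uniformly. Writing $\nu_{\rho} = e^{\rho} \mu / \int e^{\rho}$, Proposition \ref{p:limit} gives
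\begin{align*}
\int \left( \log \sigma(g') - \rho \right) d\nu_{\rho} \leq \ell(\rho).
\end{align*}
Hence for any two smooth functions $\rho$ and $\rho'$,
\begin{align*}
\ell(\rho') - \ell(\rho) \leq - \int (\rho' - \rho) \, d\nu_{\rho}.
\end{align*}
Sum this inequality over finer and finer partitions of the segment from $0$ to $\rho$. The result is
\begin{align*}
\ell(\rho) - \ell(0) \leq - \int_0^1 \int \rho \, d\nu_{t\rho} \, dt = - \log \int e^{\rho}.
\end{align*}
For $\rho = \log \sigma(g')$ we have $\ell(\rho) \geq 0$, and so $\int \sigma(g') \leq e^{\ell(0)}$. Applying this to $\tfrac{1}{2}(h + g')$ yields
\begin{align} \label{f:volume}
\int \tr_h g' + \int \sigma_2(g') \leq V_0 := 2^n e^{\ell(0)} \qquad \text{for all } g' \in \cP.
\end{align}
By Lemma \ref{l:approx} the same bound holds for each $g_{\infty}$.

Next we construct closed currents. Given $\rho$, consider the semipositive $W^{1,2}$ forms
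\begin{align*}
S_j = \hat y^2 \gw_g, \qquad \hat y = \min(y / y_0, 1).
\end{align*}
By (\ref{f:masses}) and (\ref{f:volume}), $\limsup \int \tr_h S_j \leq V_0$ and $\int \hat y^2 \sigma_2 \leq C$, where $C$ may now depend on $y_0$. On the support of $y$ we have $cu \leq W \leq C \sigma$. So for $i \neq k$, using (\ref{f:abounds}),
\begin{align*}
\lambda_i \lambda_k \lambda_l \leq u \sigma_2 \leq \frac{C}{c} \sigma \sigma_2, \qquad \frac{\lambda_k^2}{a_i} \leq \frac{W \lambda_i \lambda_k}{c} \leq \frac{C}{c} \sigma \sigma_2.
\end{align*}
The first inequality controls the components $T_{i k \bar l}$ of $\del \gw_g$. The second controls the components $\lambda_k \del_i \hat y$ of $\del \hat y \wedge \gw_g$. Thus (\ref{f:ybound}) gives
\begin{align*}
\int \brs{d S_j} \leq&\ \frac{C}{\sqrt c} \left( \int \sigma \big( \brs{\del y}_a^2 + y^2 \brs{T}_g^2 \big) \right)^{\frac{1}{2}} \left( \int \hat y^2 \sigma_2 \right)^{\frac{1}{2}}\\
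\leq&\ \frac{C}{\sqrt{cR}} = C R^{-\frac{1}{2n}}.
\end{align*}
So a subsequence of $S_j$ converges to an element $S$ of
\begin{align*}
\mathcal S = \left\{ \text{closed positive $(1,1)$ currents with } \textstyle\int \tr_h S \leq V_0 \right\}.
\end{align*}
The set $\mathcal S$ is convex and weakly compact, and it does not depend on $\rho$.

Let $X^{i \bar l}$ be a smooth positive definite Hermitian tensor with $\int X \cdot h = 1$, and carry out this construction with $e^{\rho} = X \cdot h$. Where $g > 0$ we have $X \cdot g \geq e^{\rho} / v$. By the Cauchy--Schwarz inequality and Lemma \ref{l:basic} (4),
\begin{align*}
\left( \int \hat y \sqrt{w e^{\rho}} \right)^2 \leq \int_{\{y > 0\}} w v \int \hat y^2 X \cdot g \leq 2n \int X \cdot S_j.
\end{align*}
The left side tends to $1$ by Proposition \ref{p:limit}. Hence for every positive definite $X$ there is $S \in \mathcal S$ with
\begin{align} \label{f:minimax}
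\int X \cdot S \geq \frac{1}{2n} \int X \cdot h.
\end{align}

Suppose that no element of $\mathcal S$ dominates $\gw_h / 2n$. The Hahn--Banach theorem then separates $\mathcal S$ strictly from the closed convex set of currents which do. The separating functional is a smooth semipositive tensor $X$ with $\sup_{\mathcal S} \int X \cdot S < \frac{1}{2n} \int X \cdot h$. Adding a small multiple of $h^{-1}$ to $X$ contradicts (\ref{f:minimax}). So $M$ carries a K\"ahler current, and it is K\"ahler by (a) and (c).

Finally, the $\del\delb$-lemma provides a closed real $(1,1)$-form $\alpha$ in the Aeppli class of $h$. Choose a K\"ahler form $\gw_0 \leq \gw_h$. For $V$ and $\gw$ as in (b), Stokes' theorem gives
\begin{align*}
\int_V (\alpha - \gw_0) \wedge \gw^{\dim V - 1} = \int_V (\gw_h - \gw_0) \wedge \gw^{\dim V - 1} \geq 0.
\end{align*}
So $\alpha - \gw_0$ is nef and $\alpha$ represents a K\"ahler class. This proves (3).
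\end{proof}

\begin{proof}[Proof of Corollary \ref{c:kahler}] For (1), let $\Omega$ be a closed real $2$-form whose $(1,1)$ part is a metric $\gw_h$. Then $h$ is pluriclosed. Any metric $\gw = \gw_h + d^{1,1}\alpha$ is the $(1,1)$ part of $\Omega + d\alpha$, whose $(2,0)$ part we call $\beta$. The form $(\Omega + d\alpha)^n$ is the sum of $\gw^n$ and positive multiples of the nonnegative forms $\beta^k \wedge \bar\beta^k \wedge \gw^{n-2k}$. Hence $\int \gw^n \leq \int \Omega^n$, and condition (2) of Theorem \ref{t:main} holds.

For (2), take $\Theta$ to be the $(n-1)$-st power of the balanced metric. For (3), take $\Theta = \IP{S^{n-1}}$. This current is closed when its mass is finite (\cite{BEGZ} Theorem 1.8). It dominates $S_{ac}^{n-1}$, as one sees by mollifying the truncations of a local potential and applying Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:distribution}] For a closed positive current $\Theta$ of bidimension $(1,1)$, let $D_{\Theta}(x) \subset T_x^{1,0} M$ be the image of $\Theta_{ac}(x)$. Choose a sequence of such currents along which $\int \dim D_{\Theta}$ tends to its supremum. A convergent combination $\Theta_0$ of them with positive coefficients attains the supremum. Since $D_{\Theta_0 + \Theta} = D_{\Theta_0} + D_{\Theta}$, we have $D_{\Theta} \subset D_{\Theta_0}$ almost everywhere for every $\Theta$. By Theorem \ref{t:main}, $D_{\Theta_0}$ is a proper subspace almost everywhere.
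\end{proof}

\end{document}
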